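\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\res}{\mathord{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\seq}[1]{\langle #1\rangle}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pcf}{pcf}
\DeclareMathOperator{\Ult}{Ult}

\title[GCH on a stationary and co-stationary set]{The GCH on a Stationary and Co-stationary Subset of a Singular Cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03E35, 03E55, 03E04}
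\keywords{Generalized continuum hypothesis, Singular cardinal hypothesis, Silver's theorem, Extendible cardinal, Iterated ultrapower}

\begin{document}

\begin{abstract}
From an extendible cardinal we construct a model with a singular strong limit cardinal of cofinality $\omega_1$ below which $2^\nu=\nu^+$ holds on a stationary set and $2^\nu=\nu^{++}$ holds on a stationary set. This answers a question of Gitik, and shows that a pcf principle of Gitik, Schindler and Shelah can fail.

The two sets can be prescribed, and $\omega_1$ can be replaced by a larger regular cardinal.
\end{abstract}
\maketitle

\section{Introduction}

By the theorem of William Easton \cite{Easton}, the power function on the regular cardinals obeys only monotonicity and K\"onig's inequality. The first deeper law at the singular cardinals was found by Jack Silver \cite{Silver}: if $\kappa$ is singular of uncountable cofinality and $2^\nu=\nu^+$ for stationarily many cardinals $\nu<\kappa$, then $2^\kappa=\kappa^+$. It has not been known whether this hypothesis is really weaker than asking for GCH on a club.

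The classical global results do not decide the matter. In the models of Matt Foreman and Hugh Woodin \cite{FW}, James Cummings \cite{Cummings} and Carmi Merimovich \cite{Gap}, the power function behaves uniformly on a club. At the end of \cite{Gap} Merimovich asked if such a club can be avoided, both in the class of all cardinals and below $\aleph_{\omega_1}$. For a proper class, or below an inaccessible cardinal, Moti Gitik and Merimovich \cite{GM} showed that it can; another proof is in \cite{GJ}. Below a singular cardinal of cofinality $\omega_1$, Gitik \cite{Two} obtained two stationary sets with the gaps $2$ and $3$.

The case in Silver's theorem, where one of the gaps is $1$, is Problem 4 of Gitik's address \cite{ICM}. Gitik, Ralf Schindler and Saharon Shelah \cite{GSS} explained why it is harder. For $\kappa$ singular of uncountable cofinality they considered the principle
\begin{itemize}
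\item[$(*)_\kappa$] there is an increasing continuous sequence $\seq{\kappa_i\mid i<\cf\kappa}$ of singular cardinals, cofinal in $\kappa$, such that $\max\pcf\{\kappa_j^+\mid j<i\}=\kappa_i^+$ for every limit $i$.
\end{itemize}
They proved that under $(*)_\kappa$ the GCH either holds on a club of $\kappa$ or fails on a club of $\kappa$, and that the failure of $(*)_\kappa$ implies projective determinacy. Thus strong cardinals are not enough. They left open the consistency of $\lnot(*)_\kappa$, and of GCH on a stationary and co-stationary set.

We show that both are consistent.

\begin{theorem*}
If an extendible cardinal is consistent, then so is a singular strong limit cardinal $\kappa$ of cofinality $\omega_1$ such that both $\{\nu<\kappa\mid 2^\nu=\nu^+\}$ and $\{\nu<\kappa\mid 2^\nu=\nu^{++}\}$ are stationary.
\end{theorem*}

Here is the plan. We iterate extendibility embeddings. Above each limit point $\kappa_\alpha$ of the critical sequence we add a set $A_\alpha$ which lists the short sequences in $\kappa_\alpha$. The list has length $\kappa_\alpha^+$ where we want GCH, and length $\kappa_\alpha^{++}$ elsewhere. Two things must be proved. The first is that later lists add no small sets. This takes the place of Prikry's condition. The second is that a long list at $\kappa_\delta$ does not collapse $\kappa_\delta^{++}$.

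The second point is where $(*)$ has to be defeated. The iteration maps give a scale of length $\kappa_\delta^+$ in $\prod_{\gamma<\delta}\kappa_\gamma^+$. Each member of this scale is in our model, and the scale must not be. So the model must be unable to recognize its members. What makes this possible is that the target of an extendibility embedding is a true rank initial segment. Therefore the later steps of the iteration can be applied to an \emph{earlier} model. The result is a model in which the composite embedding is an element, and in which its seeds have many copies of the same type.

Several ideas are borrowed. Viewing Prikry type extensions through iterated ultrapowers goes back to Bukovsk\'y \cite{BukIter} and Dehornoy \cite{Dehornoy}. For extenders it requires carrying a generic filter along the iteration and modifying it, as in \cite{Revisited,BHU,Hayut}. Making an inaccessible the successor of a singular cardinal by a tower of supercompact measures is from \cite{Supercompact}. Preserving a double successor by replacing a condition with a copy, whose $n$-th level has the same type to a depth tending to infinity, is the idea of Gitik's short extenders forcing \cite{Short}. As in \cite{Gap}, we preserve a cardinal through properness for large elementary submodels.

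The paper is organized as follows. Section \ref{sec:iter} sets up the iteration, and section \ref{sec:form} collects facts on small generic extensions. The forcing $\PP$ is defined in section \ref{sec:P}. In section \ref{sec:basic} we show that the construction can be restarted at any later time. Sections \ref{sec:types} and \ref{sec:hom} contain the analysis of types, which section \ref{sec:proper} uses to preserve $\kappa_\delta^{++}$. The power function is computed in section \ref{sec:card}, and the consistency theorem is stated in section \ref{sec:con}. Section \ref{sec:rem} lists what remains open.

\section{The iteration}\label{sec:iter}

We fix an extendible cardinal $\kappa$, a regular uncountable $\mu<\kappa$, and a set $S\subseteq\{\alpha<\mu\mid\cf\alpha=\omega\}$. There are inaccessibles above $\kappa$; let $\Lambda$ be one.

For each $\gamma<\mu$ take an elementary embedding of $V_{\Lambda+1}$ into a rank initial segment of $V$, with critical point $\kappa$. Let $e_\gamma$ be its restriction to $V_\Lambda$, and let $\Theta_\gamma=\sup e_\gamma''\Lambda$. We choose them so that
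\[
e_\gamma(\kappa)>\Lambda,\qquad e_\gamma(\kappa)>\sup_{\gamma'<\gamma}\Theta_{\gamma'}.
\]
Then $e_\gamma(\kappa)$ is inaccessible, and $\Theta_\gamma$ is a strong limit of cofinality $\Lambda$. Form $\Ult(V,e_\gamma)$ using functions with domain in $V_\Lambda$ and seeds in $V_{\Theta_\gamma}$. For $\theta<\Lambda$, the map $e_\gamma\res\theta$ and all $\theta$-sequences of seeds are seeds. Hence the ultrapower is well founded and closed under sequences of length less than $\Lambda$. It contains $V_{\Theta_\gamma}$, and the ultrapower map sends $\Lambda$ to $\Theta_\gamma$.

\begin{definition}
A \emph{time} is $0$ or a successor ordinal below $\mu$. The \emph{iteration from the time $\beta$} is $\seq{M_\gamma,j_{\gamma,\gamma'}\mid\beta\le\gamma\le\gamma'\le\mu}$, where $M_\beta=V$,
\[
M_{\gamma+1}=\Ult(M_\gamma,j_{\beta,\gamma}(e_\gamma)),
\]
and direct limits are taken at limits. We write $j_\gamma=j_{\beta,\gamma}$, $\kappa_\gamma=j_\gamma(\kappa)$ and $\Lambda_\gamma=j_\gamma(\Lambda)$.
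\end{definition}

This is a linear iteration of countably complete extenders, so its models are well founded. The sequence of the $\kappa_\gamma$ is increasing and continuous. For $\gamma<\gamma'$ the map $j_{\gamma,\gamma'}$ has critical point $\kappa_\gamma$, and is continuous at ordinals of $M_\gamma$-cofinality at least $\Lambda_\gamma$. The feature which we will exploit is that
\begin{equation}\label{eq:real}
\text{$M_\gamma$ and $M_{\gamma+1}$ have the same sets of rank less than $\Lambda_{\gamma+1}$.}
\end{equation}
If $\beta'>\beta$ is a time, the part of the iteration after $\beta'$ is the iteration from $\beta'$ as defined in $M_{\beta'}$. So whatever we prove in $V$ can be used in $M_{\beta'}$.

\begin{definition}
A \emph{seed sequence} is $\vec c=\seq{c_\gamma\mid\gamma<\mu}\in V$, where $c_\gamma$ is a bounded subset of $\Theta_\gamma$. Its value at $\alpha$ is
\[
d_\alpha(\vec c)=\{\seq{\gamma,\eta}\mid\beta\le\gamma<\alpha,\ \eta\in j_{\gamma+1,\alpha}(j_\gamma(c_\gamma))\}.
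\]
We say $\vec c\,'$ \emph{extends} $\vec c$ if there is $f\in V_\Lambda$ with $c_\gamma=e_\gamma(f)(c'_\gamma)$ for all $\gamma$.
\end{definition}

In this case $d_\alpha(\vec c)$ is obtained by applying $j_\alpha(f)$ to the sections of $d_\alpha(\vec c\,')$. Bounded subsets of $\Theta_\gamma$ code all elements of $V_{\Theta_\gamma}$. So fewer than $\Lambda$ seed sequences always have a common extension.

\begin{lemma}\label{lem:gen}
Every element of $M_\alpha$ is $j_\alpha(f)(b)$, where $\dom f\in V_\Lambda$ and $b$ is the restriction of some $d_\alpha(\vec c)$ to finitely many $\gamma$. In particular it belongs to $j_\alpha(Z)$ for some $Z$ of size less than $\Lambda$.
\end{lemma}

\begin{proof}
Only the successor step needs an argument. An element of $M_{\gamma+1}$ is $j_{\gamma,\gamma+1}(f)(y)$ with $f\in M_\gamma$ and $y\in j_\gamma(V_{\Theta_\gamma})$. By induction $f=j_\gamma(F)(b)$ and $y=j_\gamma(g)(b)$, where $g$ maps into $V_{\Theta_\gamma}$. Since $\cf\Theta_\gamma=\Lambda$, we have $g\circ e_\gamma^{-1}\in V_{\Theta_\gamma}$. Let $c_\gamma$ code this function. It remains to note that $y=j_\gamma(g\circ e_\gamma^{-1})(j_{\gamma,\gamma+1}(b))$.
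\end{proof}

\section{Small extensions and formulas}\label{sec:form}

Let $\nu$ be inaccessible. A set is \emph{$\nu$-small} over $V$ if it lies in a generic extension of $V$ by a forcing in $V_\nu$. \emph{Small} means $\kappa$-small, and over $M_\gamma$ it means $\kappa_\gamma$-small. We use the following standard facts about a small $a\subseteq V$.
\begin{itemize}
\item The maps $j_\gamma$ lift to $V[a]\to M_\gamma[a]$.
\item If a forcing in $V$ is closed under decreasing sequences of length less than $\Lambda$, then each of its dense open subsets in $V[a]$ contains one from $V$. It adds to $V[a]$ no sequences of ordinals of length less than $\Lambda$.
\item If $Y\prec V_\Omega$ and $V_\kappa\subseteq Y\in V$, then $Y[a]\prec V_\Omega^{V[a]}$ and $Y[a]\cap V=Y$.
\end{itemize}
Here and below $V_\Omega$ is sufficiently elementary in $V$. Its elementary submodels are assumed to contain the parameters of the construction, which we do not display.

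A \emph{formula} is built from atoms by negations and disjunctions of arbitrary sets. A \emph{term} is, recursively, a set of pairs $\seq{t',\psi}$ of a term and a formula. Its value under a valuation $v$ of the atoms is
\[
t[v]=\{t'[v]\mid\seq{t',\psi}\in t,\ v\vDash\psi\}.
\]
Assertions in the language of set theory are called \emph{statements}, and may mention the ground model. Two formulas are \emph{equivalent over} a partial valuation $v$ if they agree under all valuations extending $v$, in all generic extensions. By $\Sigma^1_1$-absoluteness after a collapse, this notion is absolute.

\begin{lemma}\label{lem:form}
Let $Z$ be a set of atoms, and let $v$ range over the $\nu$-small valuations of $Z$.
\begin{enumerate}
\item For every statement $\phi$ and $z\in V$ there is a formula $\psi\in V$, of rank less than $\rank Z+\nu+\omega$, such that for all $v$ we have $V[v]\vDash\phi(z,v)$ iff $v\vDash\psi$.
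\item For every definition of a set in $V[v]$ from $z\in V$ and $v$, there is a term $t\in V$ such that $t[v]$ is this set, for all $v$ for which the definition succeeds.
\item For each $v$, every sequence in $V[v]$ of formulas in atoms from $V$ is termwise equivalent over $v$ to a sequence in $V$. If $\nu$ and the ranks of $Z$ and of the sequence are below $\Lambda$, the new sequence is in $V_\Lambda$.
\end{enumerate}
The formula in (1) and the term in (2) are definable from $z$, $Z$ and $\nu$.
\end{lemma}

\begin{proof}
Consider the maps $\pi\colon Z\to B$, where $B\in V_\nu$ is a complete Boolean algebra completely generated by the range of $\pi$. For $b\in B$ let $\sigma^\pi_b$ be the disjunction of the formulas of least rank having Boolean value $b$. Let $\Gamma^\pi$ be the conjunction of all the formulas
\[
z'\leftrightarrow\sigma^\pi_{\pi(z')},\qquad
\sigma^\pi_{-b}\leftrightarrow\lnot\sigma^\pi_b,\qquad
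\sigma^\pi_{\sum X}\leftrightarrow\bigvee_{b\in X}\sigma^\pi_b
\]
for $z'\in Z$, $b\in B$ and $X\subseteq B$. If $v\vDash\Gamma^\pi$, then $\{b\mid v\vDash\sigma^\pi_b\}$ is a $V$-generic filter which induces $v$ and generates $V[v]$. Every $\nu$-small $v$ satisfies some $\Gamma^\pi$.

For (1) take $\bigvee_\pi(\Gamma^\pi\land\sigma^\pi_{\|\phi\|})$. For (2) take, for each $\pi$, the union of the $B$-names of least rank for the defined set. Replace each $b$ in it hereditarily by $\Gamma^\pi\land\sigma^\pi_b$, and take the union over $\pi$. For (3) fix $\pi$ with $v\vDash\Gamma^\pi$, and translate names of formulas recursively. The translation $\dot\psi^*$ is the disjunction of the formulas
\[
\sigma^\pi_{\|\dot\psi=z'\|}\land z',\qquad
\sigma^\pi_{\|\dot\psi=\lnot\dot\chi\|}\land\lnot\dot\chi^*,\qquad
\sigma^\pi_{\|\dot\chi\text{ is a disjunct of }\dot\psi\|}\land\dot\chi^*,
\]
where $z'$ ranges over the relevant atoms and $\dot\chi$ over names of lower rank.
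\end{proof}

We often use the lemma together with an elementary embedding $j$. If $\psi$ is as in (1) and $v$ is $j(\nu)$-small over the target model, then $j(\psi)$ tells whether $\phi(j(z),v)$ holds.

\section{$\PP$-Forcing}\label{sec:P}

We are going to add a set $A_\alpha\subseteq j_\alpha(\Lambda^+)$ for each limit $\alpha<\mu$. Note that $j_\alpha(\Lambda^+)<\kappa_{\alpha+1}$. The atom $\dot a_{\alpha,\xi}$ stands for $\xi\in A_\alpha$, and $A\res\beta$ is the sequence of the $A_\alpha$ with $\alpha<\beta$.

For each $\alpha\in S$ fix a sequence of times $0=\beta_0<\beta_1<\dotsb$ cofinal in $\alpha$, with $\beta_{n+1}>\beta_n+1$. The \emph{levels} of $\alpha$ are the $n<\omega$. A limit $\alpha\notin S$ has the single level $0$, with $\beta_0=0$ and $\beta_1=\alpha$.

A condition at $\alpha$ is a program which fills a table, one row for each instruction. At each level, a row has a set of finite sequences of ordinals as its value. The atom $\dot x(n,\zeta,s)$ says that $s$ belongs to the value of row $\zeta$ at level $n$. Besides the atoms listed below, every formula attached to level $n$ may use the $\dot a_{\gamma,\xi}$ with $\gamma<\beta_{n+1}$.

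\begin{definition}
An \emph{$n$-circuit} is a formula in $V_\Lambda$ in atoms $\dot x(i,\zeta,s)$ with $i\le n$, and atoms $\dot x(n,\zeta,s\cat*)$ with $s\ne\emptyset$. It \emph{computes} the set of those $s'\in\Lambda^{<\omega}$ for which it becomes true when $*$ is replaced by $s'$.

An \emph{$n$-key} is a function $k$ from $\Theta_{\beta_n}^{<\omega}$ to formulas in atoms $\dot d_s$, such that $k\res\theta^{<\omega}\in V_{\Theta_{\beta_n}}$ for all $\theta<\Theta_{\beta_n}$. A \emph{key sequence} $\vec k$ consists of an $n$-key $k_n$ for each $n$.
\end{definition}

Write $(x)_s=\{s'\mid s\cat s'\in x\}$, and call this a \emph{section} of $x$. A circuit reads a bounded part of the earlier levels, and boundedly many proper sections of its own level. Substituting circuits into circuits gives circuits.

\begin{definition}
A \emph{program} for $\alpha$ is a sequence of fewer than $\Lambda$ instructions. Instruction $\zeta$ has a \emph{label} $\xi_\zeta<\Lambda^+$, different from the earlier labels, and is of one of three kinds.
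\begin{enumerate}
\item A \emph{source}. Its label is the least ordinal above all earlier labels. It carries the part $\seq{c^\zeta_\gamma\mid\gamma<\alpha}$ of a seed sequence. For each level $n$ it carries a partial function in $V_\Lambda$ from $\Lambda^{<\omega}$ to formulas in atoms $\dot c(\zeta,\gamma,\eta)$ with $\gamma<\beta_{n+1}$.
\item A \emph{key instruction}. It comes right after a source, and its label is above all earlier labels. It carries a key sequence $\vec k^\zeta$.
\item A \emph{derived instruction}. Its label is below some earlier label; let $\xi^+$ be the least such earlier label. For each $n$ it carries an $n$-circuit mentioning only rows $\zeta'<\zeta$ with $\xi_{\zeta'}\le\xi^+$.
\end{enumerate}
Each instruction also has an \emph{output} $\chi_\zeta\in V_\Lambda$. This is a formula in the $\dot a_{\gamma,\xi}$ with $\gamma<\alpha$, and the $\dot x(n,\zeta',s)$ with $\zeta'\le\zeta$ and $\xi_{\zeta'}\le\xi_\zeta$. If $\alpha\notin S$ only sources are allowed, so all labels are below $\Lambda$.
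\end{definition}

\begin{definition}
At a time $\beta<\alpha$ the following have \emph{expired}: the seeds $c^\zeta_\gamma$ with $\gamma<\beta$; level $n$ of a source if $\beta_{n+1}\le\beta$; and level $n$ of any other instruction if $\beta_n<\beta$.

$\PP^\alpha_\beta$ is the set of programs for $\alpha$ from which the expired data are omitted, and in which no formula mentions an expired atom. A stronger program is an end extension. $\PP_\beta$ is the full support product of the $\PP^\alpha_\beta$ for limit $\alpha\in(\beta,\mu)$.
\end{definition}

Clearly $\PP_\beta$ is closed under decreasing sequences of length less than $\Lambda$.

Consider the iteration from $\beta$. Suppose that $p\in\PP^\alpha_\beta$ and that $A\res\alpha$ is known. The \emph{oracles} of $p$ are
\[
C_\gamma=\{\seq{e_\gamma(\zeta),\eta}\mid\eta\in c^\zeta_\gamma\}
\qquad\text{and}\qquad
K_n\colon\seq{e_{\beta_n}(\zeta),s}\mapsto k^\zeta_n(s).
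\]
Let $C^*_\gamma=j_{\gamma+1,\alpha}(j_\gamma(C_\gamma))$ and $K^*_n=j_{\beta_n+1,\alpha}(j_{\beta_n}(K_n))$. In the latter, $j_{\beta_n+1,\alpha}$ is applied to the bounded parts, which is possible by \eqref{eq:real}.

We \emph{evaluate} $p$ by going through the instructions of $j_\alpha(p)$ in order. The atom $\dot c(\zeta,\gamma,\eta)$ is true iff $\seq{\zeta,\eta}\in C^*_\gamma$. The value at level $n$ is defined as follows.
\begin{itemize}
\item For a source, it is the set of $s$ whose formula is defined and true.
\item For a key instruction $\zeta$, it is the set of $s$ for which $K^*_n(\zeta,s)$ is defined and true, with $\dot d_{s'}$ read as $\dot x(n,\zeta-1,s')$.
\item For a derived instruction, it is the set computed by its circuit.
\end{itemize}
The \emph{output set} of $p$ is the set of labels of $j_\alpha(p)$ whose output is true.

\begin{definition}
Let $a=\seq{A_\alpha\mid\alpha<\beta\text{ limit}}$ be a small sequence of bounded subsets of $\kappa$. A \emph{run from $\beta$ over $V[a]$} is given by a filter $G\subseteq\PP_\beta$ generic over $V[a]$. By recursion on limit $\alpha>\beta$, let $A_\alpha$ be the union of the output sets of the programs in $G(\alpha)$. For times $\beta'\ge\beta$ and limit $\alpha>\beta$ put
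\[
N_{\beta'}=M_{\beta'}[A\res\beta'],\qquad W_\alpha=M_\alpha[A\res(\alpha+1)].
\]
\end{definition}

An assertion about all runs over $V[a]$ is an assertion about what $\PP_\beta$ forces. So it is a statement in $V[a]$.

\begin{lemma}\label{lem:code}
Let $\alpha>\beta$ be a limit, $\vec c$ a seed sequence, and $\seq{\chi_\eta\mid\eta<\theta}\in V_\Lambda$ a sequence of formulas in atoms $\dot d_s$. There is $\xi$ such that for all $\eta<j_\alpha(\theta)$,
\[
\xi+\eta\in A_\alpha\iff j_\alpha(\vec\chi)_\eta\text{ is true of }d_\alpha(\vec c).
\]
Here $\xi<j_\alpha(\Lambda^+)$, and $\xi<\Lambda_\alpha$ if $\alpha\notin S$.
\end{lemma}

\begin{proof}
To a given program append a source $\zeta$ with the seeds $\vec c$, which assigns the formula $\dot c(\zeta,\gamma,\eta)$ to $\seq{\gamma,\eta}$. We call this the \emph{standard source} for $\vec c$. Its value at level $n$ is the part of $d_\alpha(\vec c)$ with $\gamma<\beta_{n+1}$. Then append $\theta$ further sources whose outputs are the $\chi_\eta$, reading from row $\zeta$. The lemma follows by density.
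\end{proof}

\section{Basic properties of $\PP$}\label{sec:basic}

Fix a run from $\beta$ and a later time $\beta'$. We want to see the rest of the run as a run from $\beta'$ over $N_{\beta'}$.

Let $\alpha>\beta'$ and $p\in\PP^\alpha_\beta$. The \emph{shift} of $p$ to $\beta'$ is obtained from $j_{\beta'}(p)$ by eliminating the expired atoms and dropping the expired data. The oracles of the expired steps are moved to $M_{\beta'}$ as above. Then, by recursion on the row, each expired atom is replaced by its truth value or by the formula which defines it.

\begin{lemma}\label{lem:shift}
The shift of $p$ belongs to $j_{\beta'}(\PP^\alpha_{\beta'})$. Its evaluation gives the same labels, unexpired values and outputs as that of $p$.
\end{lemma}

\begin{proof}
The statement $p'\in j_{\beta'}(\PP^\alpha_{\beta'})$ is meant here with formulas taken in $N_{\beta'}$, assuming that this model is closed under $\mu$-sequences; the lemma will only be used when this is known. Let $\theta<\Lambda$ bound the length of $p$ and the ranks of its source tables, circuits and outputs. Keys are consulted only at arguments in $j_{\beta'}(\theta)^{<\omega}$. So the recursion uses a $\mu$-sequence of sets of bounded rank from $M_{\beta'}$, and its result has rank less than $\Lambda_{\beta'}$. The recursion commutes with $j_{\beta',\alpha}$, so the evaluation is unchanged.

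We must check that the new formulas are legal. The only unexpired row atoms which the elimination introduces belong to sources, at a level $n$ with $\beta_n<\beta'<\beta_{n+1}$. So it is enough to see that a source reached from an instruction $\zeta$, by following references, has label at most $\xi_\zeta$.

The labels of the non-derived instructions increase, and every label is at most a non-derived label which is not listed after it. Let $\bar\xi_\zeta$ be the least non-derived label which is at least $\xi_\zeta$. If $\zeta$ is derived then $\bar\xi_\zeta$ is listed before $\zeta$, so $\xi^+\le\bar\xi_\zeta$. Hence following a reference never increases $\bar\xi$. A source reached from $\zeta$, with label above $\xi_\zeta$, would thus have label $\bar\xi_\zeta$. But every ordinal below the label of a source is at most an earlier non-derived label. This contradicts the minimality of $\bar\xi_\zeta$.
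\end{proof}

\begin{definition}
A \emph{representative} of $p\in\PP_\beta$ at $\beta'$ is a condition $p'\in j_{\beta'}(\PP_{\beta'})$, lying in $M_{\beta'}$, such that each $p'(\alpha)$ is the shift of $p(\alpha)$ with its formulas replaced by formulas equivalent over $A\res\beta'$. The seeds and keys are left as they are.
\end{definition}

A representative has the same evaluation as $p$.

\begin{lemma}\label{lem:tail}
Let $p\in\PP_\beta$, and let $Z\in V$ have size less than $\Lambda$. There is a system $p^*\in V$ of further instructions for the coordinates above $\beta'$, involving nothing which has expired at $\beta'$, with the following property. If $E\in j_{\beta'}(Z)$ is dense open in $j_{\beta'}(\PP_{\beta'})$ and $p'\in j_{\beta'}(Z)$ is a representative of $p$, then $p'\cat j_{\beta'}(p^*)$ is a representative of $p\cat p^*$ and belongs to $E$. The same holds for any subset of the coordinates.
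\end{lemma}

\begin{proof}
Work in $V$. List the pairs $\seq{p',E}$ from $Z$ such that $E$ is dense open in $\PP_{\beta'}$, and $p'\in\PP_{\beta'}$ has the same kinds and labels as $p$ above $\beta'$. The legality of further instructions depends only on the earlier kinds and labels. So we can build $p^*$ by recursion along the list, at each step lengthening it until $p'\cat p^*\in E$. Now apply $j_{\beta'}$. In $p\cat p^*$ the missing data are filled in trivially; no formula of $p^*$ refers to them.
\end{proof}

We shall use the theorem of Bukovsk\'y \cite{BukGen}. Let $M$ be an inner model of $W$, both satisfying ZFC, and let $\nu$ be an infinite cardinal of $M$. Suppose that for every function $f\in W$ from an ordinal to the ordinals there is $F\in M$ with $f(\xi)\in F(\xi)$ and $|F(\xi)|^M\le\nu$ for all $\xi$. Then $W$ is a generic extension of $M$ by a forcing which is $\nu^+$-c.c.\ in $M$.

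\begin{theorem}\label{thm:restart}
In every run from $\beta$, the following hold for every time $\beta'>\beta$.
\begin{enumerate}
\item $A\res\beta'$ is small over $M_{\beta'}$.
\item $N_{\beta'}$ contains all $\mu$-sequences of ordinals of $V[a][G]$.
\item In a generic extension of $V[a][G]$ there is $G'\subseteq j_{\beta'}(\PP_{\beta'})$, generic over $N_{\beta'}$, which is generated by representatives of members of $G$. It can be chosen to contain any one such representative. The run given by $G'$ produces the same sets $A_\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $\beta'=\gamma+1$. If $\gamma$ is a time then $A\res\beta'=A\res\gamma$, and (1) and (2) follow from the closure of $M_{\gamma+1}$ in $M_\gamma$. So for these two clauses assume $\gamma$ is a limit.

(1) Let $\nu\in[\Lambda^+,e_\gamma(\kappa))$ be a cardinal bounding the sizes of the forcings $\PP_{\beta''}\res(\gamma+1)$. Let $f\in W_\gamma$ map an ordinal to the ordinals. For each time $\beta''\in(\beta,\gamma)$ consider the partial function $j_{\beta'',\gamma}^{-1}\circ f\circ j_{\beta'',\gamma}$. By induction it lies in an extension of $M_{\beta''}$ by a forcing of size at most $j_{\beta''}(\nu)$. So it is covered by a function in $M_{\beta''}$ with values of that size. By Lemma \ref{lem:gen}, and taking a pointwise union, the covering function may be taken to be $j_{\beta''}(F_{\beta''})$.

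The sequence of the $F_{\beta''}$ is in $V[a]$. Hence one function $F\in V$, with values of size at most $\nu$, covers all of them. Then $j_\gamma(F)$ covers $f$. By Bukovsk\'y's theorem $W_\gamma$ is a $j_\gamma(\nu^+)$-c.c.\ extension of $M_\gamma$. The complete subalgebra generated by the values of the atoms $\dot a_{\alpha,\xi}$ has size at most $j_\gamma(2^\nu)<\kappa_{\gamma+1}$. Now (1) follows from \eqref{eq:real}. We also see that $W_\gamma$ and $N_{\gamma+1}$ have the same sets of rank less than $\kappa_{\gamma+1}$.

(2) Since $a$ is small, it is enough to treat a sequence $\seq{y_i\mid i<\nu}\in V$ of ordinals, with $\nu<\kappa$. Write $y_i=j_\gamma(f_i)(b_i)$, where the $f_i$ are ordinal valued and all $b_i$ come from one $d_\gamma(\vec c)$. The sequence $j_\gamma(\seq{f_i\mid i<\nu})$ is in $M_{\gamma+1}$ by closure. By Lemma \ref{lem:code}, $d_\gamma(\vec c)$ can be read from $A_\gamma$.

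(3) By (2), the sequence of the shifts of the programs of a condition is in $N_{\beta'}$. By (1) and Lemma \ref{lem:form}(3), representatives exist; any illegal atom produced by that lemma can be replaced by falsity. If $p_1\le p$, every representative of $p$ extends to a representative of $p_1$. Force over $V[a][G]$ with the set of representatives of members of $G$, and let $G'$ be the filter generated.

Let $E\in M_{\beta'}$ be dense open, and let $p'$ represent $p\in G$. Representatives depend only on the coordinates above $\beta'$ and on $A\res\beta'$. So we argue in $V[a][G\res\beta']$ about the coordinates above $\beta'$. Given $p_1\le p$, take a representative $p'_1\le p'$ of $p_1$, and $Z$ with $p'_1,E\in j_{\beta'}(Z)$. By Lemma \ref{lem:tail}, some extension of $p_1$ has a representative in $E$ below $p'$. By density some member of $G$ has one. Thus $G'$ is generic over $M_{\beta'}$, and hence over $N_{\beta'}$. It contains a representative of each member of $G$, so it produces the same sets.
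\end{proof}

\begin{corollary}\label{cor:agree}
If $\beta'<\beta''$ are times, then $N_{\beta'}$ and $N_{\beta''}$ have the same sets of rank less than $\kappa_{\beta'}$.
\end{corollary}

\begin{proof}
One inclusion is clear. For the other, $N_{\beta''}\subseteq N_{\beta'}[G']$.
\end{proof}

\section{Types}\label{sec:types}

Until the end of section \ref{sec:proper} we fix $\delta\in S$ with its sequence $\seq{\beta_n\mid n<\omega}$. A \emph{run from level $m$} is a run from $\beta_m$. In this section and the next only $G\res\delta$ matters. We write
\begin{gather*}
M^n=M_{\beta_n},\quad N^n=N_{\beta_n},\quad A^n=A\res\beta_n,\quad d^n=d_{\beta_n}(\vec c),\\
j^{n,n'}=j_{\beta_n,\beta_{n'}},\quad j^{n,\omega}=j_{\beta_n,\delta},\quad j^n=j^{m,n},\quad j^\omega=j^{m,\omega}.
\end{gather*}

By \eqref{eq:real}, the extender of $j_{\beta_n+1,\beta_{n+1}}$ can be applied to the \emph{earlier} model $M^n$. Let $i_n\colon M^n\to\bar M^n$ be this ultrapower, formed with the functions of $M^n$ whose domains have rank less than $\Lambda_{\beta_n+1}$. Put $\bar N^n=\bar M^n[A^{n+1}]$.

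\begin{lemma}\label{lem:bar}
$\bar M^n$ is well founded, and $i_n$ agrees with $j_{\beta_n+1,\beta_{n+1}}$ below rank $\Lambda_{\beta_n+1}$. Moreover:
\begin{enumerate}
\item $\bar N^n$ agrees with $N^{n+1}$ below rank $\Lambda_{\beta_{n+1}}$, and with $N^n$ below rank $\kappa_{\beta_n+1}$.
\item The restriction of $j^{n,n+1}$ to $j^n(V_\Lambda)$ is $i_n(j^n(e_{\beta_n}))$, so it belongs to $\bar M^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose countably many functions in $M^n$ witness ill foundedness. Collapsing the union of their ranges turns them into functions in $M_{\beta_n+1}$, so $M^{n+1}$ would be ill founded.

In $M^n$ the cofinality of $\Lambda_{\beta_n+1}$ is $\Lambda_{\beta_n}$, which is below the critical point $\kappa_{\beta_n+1}$ of $i_n$. So $i_n$ is continuous at $\Lambda_{\beta_n+1}$, and $\bar M^n$ agrees with $M^{n+1}$ below rank $\Lambda_{\beta_{n+1}}$. Now (1) follows from Theorem \ref{thm:restart}(1), Corollary \ref{cor:agree} and \eqref{eq:real}. For (2), $i_n$ fixes the domain of $j^n(e_{\beta_n})$ pointwise, so it sends this map to $i_n\circ j^n(e_{\beta_n})$.
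\end{proof}

\begin{definition}
$\XX_n$ is the set of subsets of $\Lambda_{\beta_{n+1}}^{<\omega}$ which lie in $\bar N^n$. A \emph{row} is a sequence $\vec x=\seq{x_n\mid n\ge m'}$ with $x_n\in\XX_n$. Let $\hat x_n$ be the union of the images under $j^{n+1,\omega}$ of the bounded parts of $x_n$.

Fix $\vec c$, and let $\vec k$ be a key sequence of $M^{m'}$. The row $\vec x(\vec k)$ is given, for $n\ge m'$, by
\[
x_n(\vec k)=\{s\mid i_n(j^{m',n}(k_n))(s)\text{ is true of }d^{n+1},A^{n+1}\}.
\]
Such rows are said to be \emph{keyed on $\vec c$}.
\end{definition}

If a key instruction carrying $\vec k$ follows the standard source for $\vec c$, then its value at level $n$ is $\hat x_n(\vec k)$.

\begin{lemma}\label{lem:keyed}
\begin{enumerate}
\item Let $z\in M^{m'}$. Suppose that $x_n\in\XX_n$ is uniformly definable in $\bar N^n$ from $n$, $i_n(j^{m',n}(z))$, $d^{n+1}$ and $A^{n+1}$. Then $\vec x$ is keyed on $\vec c$ by a sequence in $M^{m'}$.
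\item For every row there is a seed sequence such that the row is keyed, by a sequence in $V$, on each of its extensions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Work in $M^{m'}$, with its versions of the parameters. Let $k_n(s)$ be the formula given by Lemma \ref{lem:form}(1), with $\nu=e_{\beta_n}(\kappa)$, for the statement that $s$ belongs to the defined set. The ranks of these formulas are bounded in $\Theta_{\beta_n}$.

(2) The set $x_n$ is the value at $A^{n+1}$ of a term $i_n(f)(y)\in\bar M^n$. By Lemma \ref{lem:gen}, $f=j^n(F)(b)$, where $i_n(b)=b$. Also $\seq{b,y}=j^{n+1}(g)(b')$, where $g\in V_\Lambda$ and $b'$ is part of some $d^{n+1}$. Finally $j^{n+1}(g)=i_n(j^n(e_{\beta_n}(g)))$. The sequence of these data, as $n$ varies, is in $V[a]$. So the seed sequences involved have a common extension, and the rest has a name $z\in V$. Apply (1).
\end{proof}

Let $x\oplus y=\{\seq{0}\cat s\mid s\in x\}\cup\{\seq{1}\cat s\mid s\in y\}$.

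\begin{definition}
For $x\in\XX_n$, let $\tp^0(x)$ be the set of formulas $\psi\in N^n$, of rank less than $\Lambda_{\beta_n}$, such that $j^{n,n+1}(\psi)$ is true of $x,A^{n+1}$. Let
\[
\tp^{l+1}(x)=\seq{\tp^l(x),\{\tp^l(x\oplus y)\mid y\in\XX_n\}}.
\]
\end{definition}

By Lemma \ref{lem:bar} these types are definable in $\bar N^n$, and they belong to $N^n$.

A formula or term in $V[a]$ which speaks about a row $\seq{x_n\mid n\ge m}$ is always assumed to mention only bits in $\theta^{<\omega}$, for some $\theta<\Lambda$. The \emph{history} of $\vec x$ at $n$ is
\[
h^n=\seq{j^{i+1,n}(x_i\cap j^{i+1}(\theta)^{<\omega})\mid m\le i<n}\in N^n,
\]
where $\theta$ is large enough for the objects under discussion. For such an object $z$, let $z/h^n\in N^n$ be the result of substituting the history into $j^n(z)$.

\begin{definition}
A \emph{plan} is a pair $w=\seq{\vec l,\vec t}\in V[a]$, where the $l_n$ are natural numbers tending to infinity and the $t_n$ are terms. A row $\vec x$ \emph{follows $w$ at $n$} if
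\[
\tp^{l_n}(x_n)=j^n(t_n)[h^n,A^n].
\]
It \emph{follows} $w$ if it does so at all $n\ge m$.
\end{definition}

By Theorem \ref{thm:restart}, a run from level $m$ continues as a run from level $m'$ over $N^{m'}$. The two have the same $\omega$-sequences of ordinals, and hence the same rows from level $m'$ on. If $\vec x$ follows $w$, then its tail follows $w/h^{m'}$ in the continued run. We may always lower the $l_n$ in a plan, as long as they tend to infinity.

\begin{lemma}\label{lem:los}
Consider two runs from level $m$ over $V[a]$, and in each a row which follows $w$ at all levels below $n$. For $z\in V[a]$, the same statements about $j^n(z)$, $h^n$ and $A^n$ hold in the models $N^n$ of the two runs.
\end{lemma}

\begin{proof}
For $n=m$ there is nothing to prove. By Lemma \ref{lem:form}(1) in $V[a]$, a statement at $n+1$ says that $j^{n+1}(\psi)$ is true of $h^{n+1},A^{n+1}$, for a certain $\psi\in V[a]$ of rank less than $\Lambda$. This means $\psi/h^n\in\tp^0(x_n)$. That type is read from $j^n(t_n)[h^n,A^n]$. So we have a statement at $n$.
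\end{proof}

\begin{lemma}\label{lem:ext}
Suppose that in some run $\vec x$ follows $w$ and $\vec x\oplus\vec y$ follows $w^*$, where $l^*_n<l_n$ for all $n\ge m$. In any run over $V[a]$, if $\vec x'$ follows $w$ and $\vec x'\oplus\vec y'$ follows $w^*$ below $n$, then $y'_n$ can be chosen so that it follows $w^*$ at $n$.
\end{lemma}

\begin{proof}
In the first run, the type which $w^*$ prescribes at $n$ is among those listed by the type which $w$ prescribes. By Lemma \ref{lem:los} for $w^*$, the same is true in the second run.
\end{proof}

We now show that there are enough plans. The difficulty is that $A^{n+1}$ records seeds from earlier levels. So the type of $d^{n+1}$ could depend on earlier seeds which $d^n$ does not know.

Given $\vec c$, let $\theta\ge\kappa$ be least such that $c_\gamma\subseteq e_\gamma(\theta)$ for all $\gamma$, and let $\rho=\theta^+$. Put
\[
U_n=\{\psi\in j_{\beta_n+1}(V_\rho)\mid i_n(\psi)\text{ is true of }d^{n+1},A^{n+1}\}.
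\]

\begin{definition}
$\vec c$ is \emph{closed} in a run if there is a sequence of terms $\vec\tau\in V$ such that $U_n=j^n(\tau_n)[d^n,A^n]$ for all $n\ge m$.
\end{definition}

\begin{lemma}\label{lem:closed}
In every run, every seed sequence has a closed extension.
\end{lemma}

\begin{proof}
Let $\vec c^{\,0}$ and $p\in\PP_{\beta_m}\res\delta$ be given. Let $c_\gamma$ code $c^0_\gamma$, the oracles $C_\gamma$ of all the programs of $p$, and the bounded parts of their key oracles at step $\gamma$ which are consulted in forming shifts. Take $Z\prec V_\Omega$ of size less than $\Lambda$ with $V_\rho\cup\{p,\vec c\}\subseteq Z$.

For $n\ge m$ let $p_n$ be the part of $p$ with coordinates in $(\beta_n,\beta_{n+1})$. Let $p^*_n$ be given by Lemma \ref{lem:tail} for $p_n$, $Z$ and the time $\beta_n+1$. Let $q$ be $p$ with each $p_n$ extended by $p^*_n$. We show that $q$ forces $\vec c$ to be closed.

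Suppose $q\in G$, fix $n$, and let $\beta'=\beta_n+1$. The shift of $p_n$ to $\beta'$ is definable in $N_{\beta'}$ from $j_{\beta'}(p)$ and $d_{\beta'}(\vec c)$. Let $E$ be the set of conditions of $j_{\beta'}(\PP_{\beta'}\res\beta_{n+1})$ which decide $U_n$ over $N_{\beta'}$. It is dense open, as $U_n$ is a subset of a set of size less than $\Lambda_{\beta'}$. It is definable from $j_{\beta'}(\vec c)$, $d_{\beta'}(\vec c)$ and $A^n$. All these parameters are in $j_{\beta'}(Z)[A^n]$. Hence $j_{\beta'}(Z)$ contains a representative of $p_n$, and a dense open subset of $E$.

For any representative $p'\in j_{\beta'}(Z)$ of $p_n$, the condition $p'\cat j_{\beta'}(p^*_n)$ therefore decides $U_n$. It represents a member of $G$, so by Theorem \ref{thm:restart}(3) it decides correctly. This defines $U_n$ in $N^n$ from $j^n(\seq{p,\vec c,Z,p^*_n})$, $d^n$ and $A^n$. The seeds of the other $p^*_{n'}$ play no part. Lemma \ref{lem:form}(2) gives $\tau_n$.
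\end{proof}

We write $\vec d$ for the row $\seq{d^{n+1}\mid n\ge m}$.

\begin{lemma}\label{lem:plan}
Let $\vec c$ be closed, with terms $\vec\tau$, and let $\vec k\in M^{m'}$. Suppose $\vec d$ is the section of $\vec x(\vec k)$ at some $s\in\omega^{<\omega}$. Then, in the run continued from level $m'$, $\vec x(\vec k)$ follows a plan with $l_n=n$. The plan is definable in $N^{m'}$ from $\vec k$, $s$, $j^{m'}(\seq{\vec c,\vec\tau})$, $d^{m'}$ and $A^{m'}$.
\end{lemma}

\begin{proof}
Let $t\in M^n$ be a term of rank less than $\kappa_{\beta_n+1}$. The assertion $\tp^n(x_n(\vec k))=t[A^n]$ is a statement in $\bar N^n$ about $d^{n+1}$, $A^{n+1}$ and the images under $i_n$ of $t$, $j^{m',n}(k_n)$ and $j^n(e_{\beta_n})$. Apply Lemma \ref{lem:form}(1) in $M^n$ with $\nu=\kappa_{\beta_n+1}$. The statement holds iff the resulting formula belongs to $U_n$.

So the type is definable in $N^n$ from $j^{m',n}(k_n)$, $j^n(\vec c)$, $A^n$ and $U_n$. Now $U_n=j^n(\tau_n)[d^n,A^n]$, and for $n>m'$ the set $d^n$ is part of the history. Lemma \ref{lem:form}(2) in $N^{m'}$ gives the terms.
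\end{proof}

\begin{corollary}\label{cor:plans}
For all rows $\vec x$ and $\vec y_0$ there is a row $\vec y$, having $\vec y_0$ as a section, such that $\vec x\oplus\vec y$ follows a plan with $l_n=n$.
\end{corollary}

\begin{proof}
Take a closed $\vec c$ on which both are keyed, and let $\vec y=\vec y_0\oplus\vec d$.
\end{proof}

\section{Homogeneity}\label{sec:hom}

We define a forcing $\RR$ whose conditions are the possible results of programs for $\delta$. It forgets which rows came from seeds, which from keys, and which were derived.

\begin{definition}
A \emph{code} at level $m'$ is an object $u\in N^{m'}$ which consists of:
\begin{enumerate}
\item a set $D\in j^{m'}([\Lambda^+]^{<\Lambda})$, whose members index rows in increasing order;
\item for each $\xi\in D$ and $n\ge m'$, an $n$-circuit reading from a single input row;
\item for each $\xi\in D$, an output formula reading from the rows with labels at most $\xi$.
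\end{enumerate}
These formulas mention only levels from $m'$ on.

For a row $\vec x$, evaluating $j^{m',\omega}(u)$ on the sets $\hat x_n$ and $A\res\delta$ gives a triple
\[
r(u,\vec x)=\seq{D^r,T^r,O^r}
\]
of the labels, the table of values, and the output set. $\RR$ is the set of these triples. Tables which agree from some level on are identified.
\end{definition}

A code may be moved to any later level, by substituting the history. The restriction $r\res\xi$ of a condition to the labels below $\xi$ is again a condition.

\begin{definition}
We say $r'\le r$ if the following hold.
\begin{enumerate}
\item $D^r\subseteq D^{r'}$, and $T^{r'}$ and $O^{r'}$ restrict to $T^r$ and $O^r$.
\item For some $m'$ there is a family of circuits in $N^{m'}$ whose image under $j^{m',\omega}$ does the following at all levels from $m'$ on. For each $\xi\in D^{r'}\setminus D^r$ with $D^r\setminus\xi\ne\emptyset$, it computes the row of $r'$ at $\xi$ from the rows of $r$ with labels at most $\min(D^r\setminus\xi)$.
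\end{enumerate}
\end{definition}

This is transitive, since circuits can be moved to a common level and composed. For formulas $\varphi\in M_\delta$ in the atoms $\dot a_{\gamma,\xi}$ with $\gamma\le\delta$, define:
\begin{itemize}
\item $r\Vdash\dot a_{\gamma,\xi}$ iff $\xi\in A_\gamma$, for $\gamma<\delta$;
\item $r\Vdash\dot a_{\delta,\xi}$ iff $\xi\in O^r$;
\item $r\Vdash\bigvee\Phi$ iff $r\Vdash\varphi$ for some $\varphi\in\Phi$;
\item $r\Vdash\lnot\varphi$ iff no $r'\le r$ forces $\varphi$.
\end{itemize}
Forcing is inherited by extensions. Neither $\RR$ nor $\Vdash$ changes when the run is continued from a later level.

\begin{theorem}\label{thm:hom}
Let $w,\psi,u,u'\in V[a]$ be a plan, a formula about a row, and two codes at level $m$. Let $\varphi\in V$. Each of the following has the same truth value for all runs from level $m$ over $V[a]$, and all rows $\vec x$ which follow $w$.
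\begin{enumerate}
\item $j^\omega(\psi)$ is true of the sets $\hat x_n$ and $A\res\delta$.
\item $r(u',\vec x)\le r(u,\vec x)$.
\item $r(u,\vec x)\Vdash j^\omega(\varphi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each of these assertions is equivalent to its version at a later level $m'$, in which $h^{m'}$ has been substituted into the parameters. We use the following principle, for the assertions and for their negations.
\begin{itemize}
\item[$(\dagger)$] Suppose that for one run and one follower of $w$ there is $m'$ such that, in $N^{m'}$, the later version holds for all runs and all followers of $w/h^{m'}$. Then the assertion holds for all runs over $V[a]$ and all followers of $w$.
\end{itemize}
Indeed, the hypothesis is a statement in $N^{m'}$ to which Lemma \ref{lem:los} applies. So it holds for any other run and follower. By Theorem \ref{thm:restart}(3) it can be applied to the continuation of that run.

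Clauses (1) and (3) are proved by induction on the depth of the formula, for all $m$, $a$ and all the other parameters at once. By elementarity the induction hypothesis is available in $M^{m'}$, below the image of the depth.

(1) Atoms are handled by Lemma \ref{lem:los}, and negation is trivial. Suppose a disjunction is true for one run and follower. Some true disjunct is in the range of $j^{m',\omega}$ for some $m'$. By induction, its version at level $m'$ is true for all runs over $N^{m'}$ and all followers of $w/h^{m'}$. Apply $(\dagger)$.

(2) Suppose the relation holds for one run and follower. By $(\dagger)$ we may assume that the witnessing circuits are in $V[a]$, and that the tables agree as required from level $m$ on. The agreement of the outputs is a formula as in (1). The requirements at level $n$ are equalities between sets computed by circuits. They can be checked on bounded parts, and $j^{n,n+1}$ is continuous at $\Lambda_{\beta_n}$. So they say that a certain set of formulas, defined from $h^n$ and the images of the codes and circuits, is contained in $\tp^0(x_n)$. By Lemma \ref{lem:los} this holds for all runs and followers.

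(3) Atoms are instances of (1), and disjunctions are treated as in (1). For negation, suppose that for one run and follower there is $r'\le r(u,\vec x)$ forcing $j^\omega(\varphi)$. By Corollary \ref{cor:plans}, $r'=r(u^*,\vec x\oplus\vec y)$ where $\vec x\oplus\vec y$ follows a plan $w^*$. By $(\dagger)$, and lowering the depths in $w^*$, we may assume that $u^*$ and $w^*$ are at level $m$ and that $l^*_n<l_n$ for all $n\ge m$.

Let $\vec x'$ follow $w$ in any run. By Lemma \ref{lem:ext} there is $\vec y'$ such that $\vec x'\oplus\vec y'$ follows $w^*$. By (2), applied to $w^*$ with $u$ reading the first section, $r(u^*,\vec x'\oplus\vec y')\le r(u,\vec x')$. By induction this extension forces $j^\omega(\varphi)$.
\end{proof}

Fix a closed $\vec c$ with terms $\vec\tau$. A condition is \emph{keyed on $\vec c$} if it is of the form $r(u,\vec x(\vec k))$.

\begin{corollary}\label{cor:def}
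The relations
\[
r(u',\vec x(\vec k'))\le r(u,\vec x(\vec k)),\qquad r(u,\vec x(\vec k))\Vdash j^{m',\omega}(\varphi)
\]
on the codes, key sequences and formulas of level $m'$ are definable in $N^{m'}$ from $j^{m'}(\seq{\vec c,\vec\tau})$, $d^{m'}$ and $A^{m'}$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:plan} defines a plan for $\vec d\oplus(\vec x(\vec k)\oplus\vec x(\vec k'))$. The relation holds iff it holds for all runs and all followers of this plan.
\end{proof}

The next lemma is the replacement of a condition by a copy. Whatever can be forced using new seeds can be forced using the old seeds and new keys.

\begin{lemma}\label{lem:copy}
Let $\vec c$ be closed, and let $r$ be keyed on $\vec c$. If some extension of $r$ forces $\varphi$, then some extension of $r$ which is keyed on $\vec c$ forces $\varphi$.
\end{lemma}

\begin{proof}
Write $r=r(u,\vec x)$ with $\vec x=\vec d\oplus\vec x(\vec k)$. This row follows a plan with $l_n=n$. By Corollary \ref{cor:plans} the given extension is $r(u^*,\vec x\oplus\vec y)$, where $\vec x\oplus\vec y$ follows a plan $w^*$ with $l^*_n=n-1$. Move all these objects, and $\varphi$, to a common level $m'\ge1$.

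Let $\theta\ge\kappa_{\beta_{m'}}$ bound the bits mentioned by $w^*$. In $M^{m'}$ list as $\vec\sigma=\seq{\sigma_\eta\mid\eta<\theta'}$ all the assignments, to these bits, of formulas of rank less than $\theta^+$ in the atoms $\dot a_{\gamma,\xi}$. Then $\theta'<\Lambda_{\beta_{m'}}$. By Lemma \ref{lem:form}(1), every possible history at $n$ is the value of some $j^{m',n}(\vec\sigma)_\eta$ at $A^n$; call this value the $\eta$-th history.

Define $x^*_n\in\XX_n$ as follows. For $\eta<j^{m',n}(\theta')$, its section at $\seq{j^{n,n+1}(\eta)}$ is the least $y\in\XX_n$ such that $x_n\oplus y$ has the type which $w^*$ prescribes for the $\eta$-th history. If there is no such $y$ the section is empty, and $x^*_n$ has no other elements. Here `least' refers to the image under $i_n\circ j^{m',n}$ of a fixed well ordering of enough names. By Lemma \ref{lem:bar} this definition is of the form required in Lemma \ref{lem:keyed}(1). So $\vec x^*$ is keyed on $\vec c$.

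By recursion, let $\eta_n$ be the least index of the history of $\vec x\oplus\vec y'$ at $n$, and let $y'_n$ be the section of $x^*_n$ at $\seq{j^{n,n+1}(\eta_n)}$. By Lemma \ref{lem:ext}, $\vec x\oplus\vec y'$ follows $w^*$. By Theorem \ref{thm:hom}, $r(u^*,\vec x\oplus\vec y')$ extends $r$ and forces $\varphi$.

Finally, $\hat y'_n$ is computed by the image of the circuit
\[
\bigvee_{\eta<\theta'}\bigl(\epsilon_{n,\eta}\land\text{``}\seq{\eta}\cat*\in x^*_n\text{''}\bigr),
\]
where $\epsilon_{n,\eta}$ says that $\eta$ is the least index of the history at $n$. By recursion on $n$, $\epsilon_{n,\eta}$ is a formula about $A^n$ and bounded parts of the earlier levels of $\vec x$ and $\vec x^*$. Composing these circuits with $u^*$ gives a code over the keyed row $\vec x\oplus\vec x^*$.
\end{proof}

\section{Properness}\label{sec:proper}

From now on $G$ gives a run from time $0$ over $V$. Thus $G(\delta)$ is $\PP^\delta_0$-generic over $V[G\res\delta]$.

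For $p\in\PP^\delta_0$ let $r(p)$ be the triple of labels, values and outputs obtained by evaluating $p$. We use the same notation for programs in $j^m(\PP^\delta_{\beta_m})$. A program and its representatives give the same triple.

\begin{lemma}\label{lem:rp}
$r(p)\in\RR$, and $q\le p$ implies $r(q)\le r(p)$. For $p,q\in\PP^\delta_0$ the code and the witnessing circuits can be taken in $V$.
\end{lemma}

\begin{proof}
Level $n$ can already be evaluated at time $\beta_{n+1}$. This uses $i_n(j^n(K_n))$, and sets in $N^{n+1}$ of rank less than $\Lambda_{\beta_{n+1}}$. So it can be done in $\bar N^n$. Let $x_n\in\XX_n$ have the value of instruction $\zeta$ as its section at $\seq{\zeta}$. The final values are the sections of $\hat x_n$, so $r(p)\in\RR$.

A new instruction of $q$ whose label is below a label of $p$ is derived. It reads only rows with labels up to the next label of $p$. Composing circuits, by recursion along $q$, gives the required family.
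\end{proof}

\begin{theorem}\label{thm:proper}
Let $\Phi\in V$ be a set of at most $\Lambda$ sequences of formulas, each of length $\Lambda^+$. There is $\xi^*<\Lambda^+$ such that for every $\vec\varphi\in j^\omega(\Phi)$ some $p\in G(\delta)$ satisfies
\begin{equation}\label{eq:good}
r(p)\Vdash\lnot\bigvee_\eta\varphi_\eta,\quad\text{or}\quad r(p)\Vdash\varphi_\eta\text{ for some }\eta<j^\omega(\xi^*).
\end{equation}
\end{theorem}

\begin{proof}
Work in $V[G\res\delta]$, and let $p_0\in\PP^\delta_0$. Take a closed $\vec c$, with terms $\vec\tau$, on which $r(p_0)$ is keyed by a sequence in $V$. Let $p_1$ be $p_0$ followed by the standard source for $\vec c$. Then $r(p_1)=r(u_1,\vec x(\vec k_1))$ for some $u_1,\vec k_1\in V$.

In $V$ choose $Y\prec V_\Omega$ of size $\Lambda$, closed under sequences of length less than $\Lambda$, with
\[
V_\Lambda\cup\Phi\cup\{p_1,u_1,\vec k_1,\vec c,\vec\tau\}\subseteq Y.
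\]
Let $\xi^*=Y\cap\Lambda^+$. List the key sequences in $Y$ as $\seq{\vec k^\eta\mid\eta<\Lambda}$, and put
\[
k^*_n(\seq{e_{\beta_n}(\eta)}\cat s)=k^\eta_n(s),
\]
with the value falsity elsewhere. A bounded part of $k^*_n$ involves fewer than $\Lambda$ of the listed keys, so $k^*_n$ is an $n$-key.

Let $q$ be $p_1$ followed by a key instruction with label $\xi^*$ and keys $\vec k^*$. The last row of $r(q)$ comes from $\vec x(\vec k^*)$. If $\vec k'\in j^m(Y)$ is the $\eta$-th member of the image of our list, then for $n\ge m$
\begin{equation}\label{eq:section}
\hat x_n(\vec k')\text{ is the section of }\hat x_n(\vec k^*)\text{ at }\seq{j^{m,\omega}(\eta)}.
\end{equation}
The conditions $q$ obtained in this way are dense, so assume $q\in G(\delta)$. Fix $\vec\varphi\in j^\omega(\Phi)$, and call a program, at any time $\beta_m$, \emph{good} if it satisfies \eqref{eq:good}.

\begin{claim}
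Let $q'\le q$ in $\PP^\delta_0$. For all large $m$, every representative of $q'$ at $\beta_m$ has a good extension.
\end{claim}

\begin{proof}
Let $r_0=r(q')\res j^\omega(\xi^*)$. Its rows are rows of $r(p_1)$, or are computed from these and from the last row of $r(q)$. The circuits are in $V$, and they read only boundedly many proper sections of the last row. By the closure of $Y$, $r_0=r(u,\vec x(\vec k))$ for some $u,\vec k\in Y$.

Some extension of $r_0$ forces $\lnot\bigvee_\eta\varphi_\eta$ or forces some $\varphi_\eta$. By Lemma \ref{lem:copy} there is such an extension of the form $r'=r(u',\vec x(\vec k'))$. Take $m$ so large that $u'$ and $\vec k'$ are at level $m$, and that $\vec\varphi$ and $\eta$ have preimages under $j^{m,\omega}$. By Corollary \ref{cor:def} and the elementarity of $j^m(Y)[A^m]$, we can find such $u'$, $\vec k'$ and a preimage of such an $\eta$ inside this model. The key sequence, the set of labels and the ordinal are in $M^m$, hence in $j^m(Y)$. So $\eta<j^\omega(\xi^*)$ and $D^{r'}\subseteq j^\omega(\xi^*)$.

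Increase $m$ so that $r'\le r_0$ is witnessed from level $m$. Given a representative of $q'$ at $\beta_m$, append a derived instruction for each new label of $r'$, in increasing order, with the output given by the code of $r'$. If the new label is below a label of $r_0$, use the circuits witnessing $r'\le r_0$. Otherwise the next label above it is $j^m(\xi^*)$, and we use the circuits of $u'$ together with \eqref{eq:section}. By Lemma \ref{lem:form}(3) all these formulas can be taken in $M^m$. The resulting program $q''$ has $r(q'')\res j^\omega(\xi^*)=r'$. Hence $r(q'')\le r'$, and $q''$ is good.
\end{proof}

Suppose no member of $G(\delta)$ is good. For each $m$ take $G'$ from Theorem \ref{thm:restart}(3) at time $\beta_m$. The programs which are good or have no good extension form a dense open set in $N^m[G'\res\delta]$, and $G'(\delta)$ meets it. So some $q_m\in G(\delta)$ has a representative at $\beta_m$ with no good extension. Take $q'\in G(\delta)$ below $q$ and all the $q_m$. At every $\beta_m$, $q'$ has a representative with no good extension. This contradicts the claim.
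\end{proof}

\begin{corollary}\label{cor:reg}
In $W_\delta$ every function from $\Lambda_\delta$ to $j_\delta(\Lambda^+)$ is bounded.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:gen}, every set of size $\Lambda_\delta$ in $M_\delta$ is contained in the image of a set of size $\Lambda$. Apply the theorem first to constant sequences. For every $\varphi\in M_\delta$, some $r(p)$ with $p\in G(\delta)$ forces $\varphi$ or $\lnot\varphi$. These conditions are directed. So, by induction, $\varphi$ is true of $A\res(\delta+1)$ iff one of them forces it.

Now let $f\in W_\delta$ be such a function. By Lemma \ref{lem:form}(1) in $M_\delta$, with $\nu=\kappa_{\delta+1}$, there is a family $\seq{\varphi_{i,\eta}}\in M_\delta$ such that $\varphi_{i,\eta}$ is true iff $f(i)=\eta$. Apply the theorem to a set $\Phi$ whose image contains the sequences $\vec\varphi_i$. The first alternative in \eqref{eq:good} is impossible, so $f$ is bounded by $j^\omega(\xi^*)$.
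\end{proof}

\section{Cardinals in the final model}\label{sec:card}

Let $X\in M_\mu$ be a set of ordinals coding $j_\mu(V_\kappa)$. Regard the sequence of all the $A_\alpha$ as a set of ordinals $A$. Our model is
\[
N=L[X,A,\seq{\kappa_\alpha\mid\alpha\le\mu}].
\]

\begin{claim}\label{cl:agree}
For every time $\beta$, the models $N$ and $N_\beta$ have the same sets of rank less than $\kappa_\beta$.
\end{claim}

\begin{proof}
$N$ contains $j_\beta(V_\kappa)$ and $A\res\beta$. Conversely, $N\subseteq N_\beta[G']$ by Theorem \ref{thm:restart}.
\end{proof}

So in $N$ each such $\kappa_\beta$ is inaccessible, and $\kappa_\alpha$ is a strong limit of cofinality $\cf\alpha$ for limit $\alpha\le\mu$. For limit $\alpha<\mu$, the models $N$ and $W_\alpha$ agree below rank $\kappa_{\alpha+1}$.

\begin{claim}\label{cl:succ}
For limit $\alpha<\mu$ we have $(\kappa_\alpha^+)^N=\Lambda_\alpha$. For $\delta\in S$ we have $(\kappa_\delta^{++})^N=j_\delta(\Lambda^+)$.
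\end{claim}

\begin{proof}
Let $\theta<\Lambda$. Then $j_\alpha(\theta)$ is the union, over $\gamma<\alpha$, of the sets
\[
j_{\gamma,\alpha}''j_\gamma(\theta)=j_{\gamma+1,\alpha}(j_{\gamma,\gamma+1}''j_\gamma(\theta)).
\]
Each of these is in $M_\alpha$, and has size less than $\kappa_\alpha$ there. Their sequence is in $N$ by Theorem \ref{thm:restart}(2). So $N$ has no cardinals between $\kappa_\alpha$ and $\Lambda_\alpha$.

For every time $\beta<\alpha$, the cofinality of $\Lambda_\alpha$ in $N_\beta[G']$ is $\Lambda_\beta$. So its cofinality in $N$ is at least $\kappa_\alpha$. As $\kappa_\alpha$ is singular, $\Lambda_\alpha$ is a cardinal. The second assertion now follows from Corollary \ref{cor:reg}.
\end{proof}

Say that $y\subseteq\kappa_\alpha$ is \emph{listed at $\xi$} if $y=\{\eta<\kappa_\alpha\mid\xi+\eta\in A_\alpha\}$.

\begin{claim}\label{cl:upper}
Every $y\subseteq\kappa_\alpha$ of size at most $\mu$ is listed at some $\xi<j_\alpha(\Lambda^+)$. If $\alpha\notin S$ then $\xi<\Lambda_\alpha$.
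\end{claim}

\begin{proof}
We have $y\in V$. Write $y=\{j_\alpha(f_i)(b_i)\mid i<\mu\}$, with all $b_i$ coming from one $d_\alpha(\vec c)$. For $\eta<\kappa$ let $\chi_\eta$ say that, for some $i$, the relevant finite part of the valuation is mapped to $\eta$ by $f_i$. Apply Lemma \ref{lem:code}.
\end{proof}

\begin{claim}\label{cl:lower}
Let $\delta\in S$ and $\xi<j_\delta(\Lambda^+)$. Some countable $y\subseteq\kappa_\delta$ is not listed at any $\xi'<\xi$.
\end{claim}

\begin{proof}
We use the notation of section \ref{sec:types}. Take $p\in G(\delta)$ such that $r(p)$ has a label above $\xi+\kappa_\delta$. Take a closed $\vec c$, and $\vec k\in V$, such that the rows of $r(p)$ are sections of $\vec x=\vec d\oplus\vec x(\vec k)$. This row follows a plan $w\in V$.

Let $H_n$ consist of the sets
\[
\{\eta<\kappa_{\beta_{n+1}}\mid i_n(\vec\psi)_\eta\text{ is true of }d^{n+1},A^{n+1}\},
\]
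where $\vec\psi\in M_{\beta_n+1}$ is a $\kappa_{\beta_n+1}$-sequence of formulas from $j_{\beta_n+1}(V_\rho)$. In $N_{\beta_n+1}[G']$ the set $H_n$ has size less than the cardinal $\Lambda_{\beta_n+1}$. So there is $\eta_n\in[\kappa_{\beta_n},\Lambda_{\beta_n+1})$ which is not the maximum of a member of $H_n$. Let $y=\{\eta_n\mid n<\omega\}$. Then $y\cap\kappa_{\beta_{n+1}}\notin H_n$ for all $n$.

Suppose $y$ is listed at $\xi'<\xi$. By density there is $q\le p$ in $G(\delta)$ such that all of $[\xi',\xi'+\kappa_\delta)$ consists of labels of $r(q)$. Since $r(q)\le r(p)$, there is a sequence $\vec\chi\in M_\delta$ of formulas, mentioning a bounded set of bits, such that $\eta\in y$ iff $\chi_\eta$ is true of the sets $\hat x_n$ and $A\res\delta$.

Take $n$ with $\vec\chi=j^{n,\omega}(\vec\chi\,')$. By Theorem \ref{thm:hom}(1) at level $n+1$, the set $y\cap\kappa_{\beta_{n+1}}$ is definable in $N^{n+1}$ from $j^{n,n+1}(\vec\chi\,')$, $j^{n+1}(w)$, $A^{n+1}$ and the history $h^{n+1}$. This history consists of $j^{n,n+1}(h^n)$ and a bounded part of $x_n$. So it is definable from $d^{n+1}$, $A^{n+1}$ and a member of the range of $j_{\beta_n+1,\beta_{n+1}}$. By Lemma \ref{lem:form}(1) in $M_{\beta_n+1}$ we get $y\cap\kappa_{\beta_{n+1}}\in H_n$, a contradiction.
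\end{proof}

\section{Consistency theorem}\label{sec:con}

\begin{theorem}\label{thm:main}
Let $\kappa$ be extendible, let $\mu<\kappa$ be regular and uncountable, and let $S\subseteq\{\alpha<\mu\mid\cf\alpha=\omega\}$. Some generic extension of $V$ has an inner model $N$ of ZFC with $V_\kappa^N=V_\kappa$, in which there is an increasing continuous sequence $\seq{\kappa_\alpha\mid\alpha\le\mu}$ of strong limit cardinals such that for every limit $\alpha<\mu$
\[
2^{\kappa_\alpha}=\begin{cases}\kappa_\alpha^{++}&\alpha\in S,\\ \kappa_\alpha^+&\alpha\notin S.\end{cases}
\]
\end{theorem}

\begin{proof}
Work in the model $N$ of section \ref{sec:card}. For limit $\alpha<\mu$, $2^{\kappa_\alpha}$ is the number of subsets of $\kappa_\alpha$ of size at most $\mu$. Claims \ref{cl:succ} and \ref{cl:upper} give the upper bounds.

Let $\delta\in S$. The map sending a countable subset of $\kappa_\delta$ to the least place where it is listed belongs to $N$. By Claim \ref{cl:lower} and Theorem \ref{thm:restart}(2), its range is unbounded in $\kappa_\delta^{++}$. Hence $2^{\kappa_\delta}\ge\kappa_\delta^{++}$.
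\end{proof}

Take $\mu=\omega_1$, and let $S$ be stationary and co-stationary. It remains so in $N$, which has the same subsets of $\omega_1$ as $V$. So $\kappa_{\omega_1}$ is as in the theorem of the introduction. By \cite[Theorem 1.2]{GSS}, quoted there, we also get the following.

\begin{corollary}
If an extendible cardinal is consistent, then so is the failure of $(*)_\lambda$ at a strong limit cardinal $\lambda$ of cofinality $\omega_1$.
\end{corollary}

\section{Concluding remarks}\label{sec:rem}

\subsection{Regarding the power function in our model}
When $S$ is co-stationary, Silver's theorem gives $2^{\kappa_\mu}=\kappa_\mu^+$. Taking $\mu=\omega_2$, and for $S$ all the points of countable cofinality, we get a club on which GCH fails exactly at the cardinals of countable cofinality.

Our argument is limited to the gaps $1$ and $2$. A row accommodates $\Lambda$ many keys, which is what an elementary submodel of size $\Lambda$ requires. For a larger gap, submodels of several sizes would have to be handled together.

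\subsection{Regarding $\aleph_{\omega_1}$}
Our cardinal $\kappa_{\omega_1}$ is a limit of inaccessibles. We have not obtained the pattern below $\aleph_{\omega_1}$, where \cite{Gap} asks for it. Interleaved collapses would cross the critical points at which Theorem \ref{thm:restart} restarts the construction, so the past would no longer be small.

\subsection{Regarding the hypothesis}
We used only the embeddings $e_\gamma$. The lower bound of \cite{GSS} gives inner models with any finite number of Woodin cardinals. We do not know whether a supercompact cardinal is enough. Lemma \ref{lem:bar} needs the whole target $V_{\Theta_\gamma}$ to be contained in the ultrapower, and this is more than supercompactness provides.

\end{document}
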